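\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{The edge scaling limit of disjoint geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take $k$ non-intersecting paths that leave the origin in a common direction, and suppose that their shape is selected by a random environment: they are the disjoint semi-infinite paths of greatest total weight. We find the scaling limit of the edge of this system. In Brownian last passage percolation, the first few paths leave the $n$-th line near $(k^{1/3}+n^{1/3})^3$, with fluctuations of order $(k^{1/3}+n^{1/3})^{5/2}(kn)^{-1/6}$. We prove that their rescaled positions converge jointly as $k$ and $n$ tend to infinity, to a limit that does not depend on the relative rate of growth.

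The limit is not the Airy point process: its top point has an upper tail that is at most Gaussian. We identify its law through a variational problem over Young diagrams in the Pearcey process, which in the absence of disorder describes cusps rather than edges.

The same limit arises in the directed landscape. There we also prove that the outermost path, viewed on the time scale $k^{-1/4}$ and the spatial scale $k^{-1/6}$, converges as a random continuous function to a stationary process minus a parabola. This process is the counterpart of the Airy process for non-intersecting paths in quenched disorder.
\end{abstract}
\maketitle

\section{Introduction}

The edge of a large system of non-intersecting paths is well understood when the paths fluctuate thermally. Pr\"ahofer and Spohn \cite{PS} found the limiting finite-dimensional distributions. Corwin and Hammond \cite{CH} proved convergence to a collection of continuous curves, the Airy line ensemble, and showed that it has the Brownian Gibbs property. Aggarwal and Huang \cite{AH} then proved the conjecture, recorded in \cite{CH}, that this property and a parabolic top curve characterize the limit.

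There is a second basic source of randomness for such paths. Domain walls and crystal steps are pinned by impurities, and disorder is expected to dominate thermal motion at large scales. Kardar and Nelson \cite{KN} predicted in 1985 that it changes the way in which the density of walls vanishes at the boundary of an empty region, replacing a square root by a linear law. The edge of non-intersecting paths in a random environment should therefore belong to a universality class of its own. At zero temperature the paths are the disjoint optimizers of last passage percolation, whose continuum version in the directed landscape \cite{DOV} was constructed by Dauvergne and Zhang \cite{DZ}. We refer to them informally as disjoint geodesics.

The \emph{weights} of disjoint geodesics are described by the Robinson--Schensted--Knuth correspondence. Much less is known about their \emph{positions}. Basu, Ganguly, Hammond and Hegde \cite{BGHH} proved that $k$ disjoint geodesics of length $n$ occupy a strip whose width has order $k^{1/3}n^{2/3}$, and Dauvergne and Syed \cite{DS} proved a version of this in the directed landscape. Dauvergne and Vir\'ag \cite{DV} constructed semi-infinite disjoint geodesics and used their rigidity for large $k$ to recover the landscape from its Busemann functions. For a related positive temperature model, the Gamma-disordered Aztec diamond, Duits and Van Peski \cite{DVP} found the order of fluctuation of the turning points. To our knowledge, no limit law has been obtained at an ordinary point of the edge in any of these models.

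This article obtains such a law for semi-infinite disjoint geodesics. Theorem~\ref{thm:main} proves joint convergence of the outermost positions at a fixed level and identifies the limit. Theorem~\ref{thm:process} proves a functional limit theorem for the outermost path.

The form of the answer may be explained as follows. Seen from the $n$-th line of Brownian last passage percolation, the infinite future of $k$ geodesics is equivalent to $k$ further lines of higher drift. The multi-path weights across these $n+k$ lines are the eigenvalues of a Hermitian Brownian motion whose drift has two eigenvalues. The spectrum begins as one band and, at a certain moment, splits into bands of $k$ and $n$ eigenvalues. We will see that this is the moment at which the last geodesic leaves the $n$-th line. Thus the \emph{edge} of the disordered system corresponds to a \emph{cusp} of a system without disorder, with position in the first playing the role of time in the second. The correspondence is exact: the number of geodesics beyond a given point is the side of the Durfee square of a Young diagram that is optimal for a weight built from the eigenvalue gaps.

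Two difficulties remain once this identity is known. The optimal diagram could a priori involve curves far from the cusp, about which convergence to the Pearcey process \cite{BH,TW,AOvM} says nothing. We exclude this by Brownian Gibbs resampling, in the manner of \cite{CH}. Secondly, the identity concerns one level at a time, and so it does not determine the law of a path. For this we prove that the outermost paths of two systems in one environment cross at most three times, and deduce that a limit process is determined by its one-point law.

We draw on several earlier ideas. Our identity is a variant, centered at an interior gap, of the down-the-middle isometry of Dauvergne and Syed \cite{DS}. What we add is that the size of the optimizer records the positions of the geodesics. The comparison of non-intersecting Brownian motions with free ones through log-concavity follows Wu \cite{Wu}, whose estimates also serve in \cite{DS} to localize a maximizing index. Counting crossings of minimizers is familiar from Aubry--Mather theory, and taking weak limits jointly with the environment goes back to Aizenman and Wehr \cite{AW}.

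\subsection{Outline}
Section~\ref{sec:def} defines the models and states the identity and the other basic tools. Section~\ref{sec:main} states the main results and derives Theorem~\ref{thm:main} from three estimates. Section~\ref{sec:dl} treats the directed landscape. The estimates, and the convergence at the cusp on which they rest, are proved in Section~\ref{sec:est}. Section~\ref{sec:basic} proves the identity and the basic lemmas. Throughout, $C$ and $\kappa$ are positive constants whose values may change from line to line.

\section{Definitions and basic lemmas}\label{sec:def}

We use the terms \emph{line ensemble} and \emph{Brownian Gibbs property} as in \cite[Section 2]{CH}. By \emph{monotonicity} we mean that avoiding Brownian bridges increase stochastically with their endpoints and their boundary curves. This is \cite[Lemmas 2.6 and 2.7]{CH}, whose proof allows an upper boundary as well as a lower one.

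\subsection{Brownian last passage percolation}
Fix $n,k\ge1$ and put $N=n+k$. Let $f_1,\dots,f_N:\R\to\R$ be continuous. A path from $(x,i)$ to $(y,j)$ is given by times $x=t_{i-1}\le t_i\le\dots\le t_j=y$. It occupies line $l$ during $(t_{l-1},t_l)$ and has weight $\sum_l (f_l(t_l)-f_l(t_{l-1}))$. Paths are disjoint if they never occupy the same line at the same time, and disjoint paths are always taken to be ordered. For $x<y$, let $F_r(x,y)$ be the greatest total weight of $r$ disjoint paths from $(x,1)$ to $(y,N)$. Set
\[
\lambda_r=F_r-F_{r-1}\quad(1\le r\le N),\qquad g_i=\lambda_{k+i}-\lambda_{k+i+1}\quad(1-k\le i\le n-1).
\]
The gaps $g_i$ are continuous and non-negative \cite{DNV}.

\begin{definition}\label{def:X}
Let the $f_i$ be independent Brownian motions of variance one, with drift $0$ for $i\le n$ and drift $1$ for $i>n$. Let $X_1\ge\dots\ge X_k$ be the times at which the paths of the leftmost maximizer of $F_k(0,y)$ leave line $n$, for $y$ large.
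\end{definition}

These times are eventually independent of $y$. Indeed, the best weight with given exit times, minus $\sum_{i>n}f_i(y)$, does not depend on $y$, and it tends to $-\infty$ as the largest exit time tends to infinity. The $k$ lines with drift represent the $k$-path Busemann function \cite[Section 5]{DV}. Thus $(X_j)$ has the law of the exit times from line $n$ of the $k$ disjoint semi-infinite geodesics of direction $(1,1)$ in driftless Brownian last passage percolation. Our proofs use only Definition~\ref{def:X}.

\subsection{The directed landscape}
The length $\|\pi\|$ of a continuous path in the directed landscape $\cL$ is the infimum, over partitions of its time interval, of $\sum_i\cL(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i)$. A disjoint optimizer is a tuple of paths, strictly ordered at interior times, of greatest total length among such tuples with its endpoints. This length is written $\cL(\mathbf x,s;\mathbf y,t)$. We use the following facts.

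\begin{enumerate}
\item[(L1)] \cite[Section 10]{DOV}. The field $\cL(x,s;y,t)+(x-y)^2/(t-s)$ is invariant in law under translations, shears and the $1:2:3$ scaling. Its restrictions to disjoint time intervals are independent. For $s,t$ in a bounded interval, its modulus is at most a random constant times $\log^2(2+|x|+|y|)$.
\item[(L2)] \cite[Theorem 1.2]{DZ}. Let $A_n(\mathbf x)$ be the greatest weight of $k$ disjoint paths from $(0,1)$ to the points $(x_i,n)$, across driftless Brownian motions. If $x_i=n+2n^{2/3}z_i$, then $n^{-1/3}(A_n(\mathbf x)-kn-\sum x_i)$ converges in law, locally uniformly in $\mathbf z$, to $\cL(0^k,0;\mathbf z,1)$.
\item[(L3)] \cite[Section 6]{DV}. For fixed $k$, starting point and direction $d$, there is almost surely a unique tuple of semi-infinite paths $\pi_1>\dots>\pi_k$ from that point, with $\pi_j(t)/t\to d$, which is a disjoint optimizer on every bounded interval. We call it a \emph{$k$-fan}. For the fan from the origin with $d=0$, the vector $\pi(1)$ is the unique maximizer of $\cL(0^k,0;\mathbf z,1)+W(\mathbf z)$. The Busemann function $W$ is independent of the first term. Up to an additive constant, it is distributed as the greatest weight of $k$ disjoint paths from the points $(z_i,1)$ to $(y,k)$, for $y$ large, across $k$ driftless Brownian motions of variance two.
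\end{enumerate}

\subsection{Filled Young diagrams}

\begin{definition}\label{def:filled}
Let $a<b<c$, and let $(g_i)$ be continuous functions on $[a,c]$, indexed by an interval of integers containing $0$. A \emph{filled diagram} consists of a finite Young diagram $\nu$, all of whose cells $\square=(p,q)$ have content $q-p$ in the index set, together with intervals
\[
[s_\square,s'_\square],\qquad a\le s_\square\le b\le s'_\square\le c,
\]
that weakly shrink as $p$ or $q$ increases. Writing $g_\square=g_{q-p}$, its \emph{weight} is
\begin{equation}\label{eq:weight}
\sum_{\square\in\nu}\big(g_\square(b)-g_\square(s_\square)-g_\square(s'_\square)\big).
\end{equation}
Its \emph{rank} is the number of diagonal cells of $\nu$. A filled diagram of rank one is a \emph{hook}. Let $w_j$ be the supremum of the weights of rank $j$, so that $w_0=0$. Let $\mass=\sup_jw_j$, and let $h$ be the least $j$ with $w_j=\mass$.
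\end{definition}

A filled diagram of rank $j$ splits into $j$ hooks, and removing its outermost hook leaves a filled diagram. This has two consequences. First, $\mass\le h\max(w_1,0)$. Second, if all hooks with more than $J$ cells have negative weight, then $\mass$ is attained and every maximizer lies in the $J\times J$ square.

A \emph{rectangle} is a set $R=[x_1,x_2]\times[y_1,y_2]$ with $x_1<x_2<y_1<y_2$. Its boundary contains two routes from $(x_2,y_1)$ to $(x_1,y_2)$. Parametrize either one by $y-x$, let $b$ be the parameter at which it turns, and apply Definition~\ref{def:filled} to the gaps $g_i(x,y)$ along it.

\begin{proposition}\label{prop:id}
For any continuous $f_1,\dots,f_N$, the following hold.
\begin{enumerate}
\item The two routes give the same numbers $w_j(R)$, and hence the same $\mass(R)$ and $h(R)$.
\item $\mass(R)=F_k(x_1,y_1)+F_k(x_2,y_2)-F_k(x_1,y_2)-F_k(x_2,y_1)$.
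\item Suppose that, as $t\to-\infty$, the ratios $f_i(t)/t$ have one limit for $i\le n$ and a larger one for $i>n$. Fix $x_2,y_1,y_2$. For all sufficiently negative $x_1$, $h(R)$ is the number of paths of the leftmost maximizer of $F_k(x_2,y_2)$ that leave line $n$ strictly after time $y_1$.
\end{enumerate}
\end{proposition}

By (2), $\mass$ is additive under subdivision of rectangles.

\begin{lemma}\label{lem:rank}
If $R\subseteq R'$, then $h(R)\le h(R')$, with equality if $\mass(R)=\mass(R')$. If $g_0>0$ throughout $R$, then $\mass(R)=0$.
\end{lemma}

\subsection{Non-intersecting Brownian motions with drift}
Suppose that the $f_i$ are independent Brownian motions of variance one with arbitrary drifts $\mu_i$. Then $t\mapsto\lambda(x,x+t)$ and $t\mapsto\lambda(y-t,y)$ are both distributed as the ordered spectrum $\Lambda(t)$ of a Hermitian Brownian motion started at zero with drift $\operatorname{diag}(\mu)$ \cite{OC,BBO}. The ensemble $\Lambda$ has the Brownian Gibbs property.

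\begin{lemma}\label{lem:dyson}
\begin{enumerate}
\item Along either route of a fixed rectangle, $\lambda$ is distributed as $\Lambda$.
\item The finite-dimensional laws of $\Lambda$ are log-concave. If $\Phi$ is a convex function of finitely many values of a path in $\R^N$, and $B$ is a standard Brownian motion, then $\EE\,\Phi(\Lambda-\EE\Lambda)\le\EE\,\Phi(B)$.
\item Each mean gap $\EE(\Lambda_r(t)-\Lambda_{r+1}(t))$ is non-decreasing in $t$.
\end{enumerate}
\end{lemma}

In particular, a centered increment of $\Lambda_r$ over a time $\delta$ is sub-Gaussian with variance parameter $\delta$. By monotone convergence, (2) also bounds exponential moments of suprema of linear functionals.

\subsection{The cusp and the Pearcey ensemble}\label{sec:cusp}
Adding a constant to all drifts does not affect the maximizers. By Brownian scaling, we may therefore use the drift $-\beta$ for $i\le n$ and $\alpha$ for $i>n$, at the cost of dividing the $X_j$ by $(\alpha+\beta)^2$. We choose
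\[
q=(k^{-1/3}+n^{-1/3})^{1/4},\quad \alpha=qk^{1/3},\quad\beta=qn^{1/3},\quad t_0=\frac k{\alpha^2}+\frac n{\beta^2},\quad E_0=\frac n\beta-\frac k\alpha .
\]
Then
\begin{equation}\label{eq:scale}
(\alpha+\beta)^2t_0=(k^{1/3}+n^{1/3})^3,\qquad(\alpha+\beta)^2=(k^{1/3}+n^{1/3})^{5/2}(kn)^{-1/6}.
\end{equation}
Put $r_0=\min(\alpha,\beta)$. We have $r_0\ge\min(n,k)^{1/4}$ and $t_0\ge r_0^2$. With these drifts, let
\[
\ell_i(\tau)=\Lambda_{k+i}(t_0+\tau)-E_0 .
\]

Let $\Sigma_r$ be the positively oriented boundary of the two truncated sectors $\{|z|\ge r,\ |\arg(\pm z)|\le\pi/6\}$, and let $p_t$ be the heat kernel. The \emph{Pearcey process} \cite{TW} is the determinantal process with extended kernel
\begin{equation}\label{eq:kernel}
K(s,x;t,y)=\frac1{(2\pi\ii)^2}\int_{\Sigma_1}dz\int_{\ii\R}dw\,\frac{e^{S_{t,y}(w)-S_{s,x}(z)}}{w-z}-\mathbf 1_{t>s}\,p_{t-s}(x-y),
\end{equation}
where $S_{\tau,x}(w)=\tau w^2/2-xw+S_0(w)$ and $S_0(w)=-w^4/4$. We need the convergence to this process in a form that keeps track of curves and their labels.

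\begin{proposition}\label{prop:pearcey}
As $\min(n,k)\to\infty$, $\ell$ converges weakly as a line ensemble to a non-intersecting ensemble $\cP:\Z\times\R\to\R$ with the Brownian Gibbs property. The law of $\cP$ is determined by two conditions: its points form the Pearcey process, and $\PP(\cP_0(\tau)>0>\cP_1(\tau))\to1$ as $\tau\to\infty$. The means converge locally uniformly, and Lemma~\ref{lem:dyson}(2),(3) hold for $\cP$, with $\Phi$ a function of increments.
\end{proposition}

We write $\gamma_i=\cP_i-\cP_{i+1}$, and $h^{\cP}(a,b,c)$ for the optimal rank in Definition~\ref{def:filled} applied to $(\gamma_i)_{i\in\Z}$. It is well defined by Proposition~\ref{prop:loc} below.

\section{Main results}\label{sec:main}

\begin{theorem}\label{thm:main}
There is a random sequence of real numbers $\chi_1\ge\chi_2\ge\cdots$, tending to $-\infty$, such that the exit times of Definition~\ref{def:X} satisfy
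\[
\left(\frac{X_j-(k^{1/3}+n^{1/3})^3}{(k^{1/3}+n^{1/3})^{5/2}(kn)^{-1/6}}\right)_{j\ge1}\Longrightarrow(\chi_j)_{j\ge1}
\]
in finite-dimensional distributions as $\min(n,k)\to\infty$. Its law is given by
\begin{equation}\label{eq:law}
\PP\big(\chi_{j_i}>a_i,\ 1\le i\le m\big)=\lim_{b\to\infty}\PP\big(h^{\cP}(a_i,b,2b)\ge j_i,\ 1\le i\le m\big).
\end{equation}
Each $\chi_j$ has a continuous distribution function, and $0<\PP(\chi_1>a)\le Ce^{-\kappa a^2}$ for all $a\ge0$.
\end{theorem}

The upper tail of a Tracy--Widom law has exponent $3/2$, so $\chi_1$ is not an affine image of a Tracy--Widom variable. When $k=n$, the edge lies at $8n$ and fluctuates on the scale $n^{1/2}$. For comparison, $n$ non-intersecting Brownian bridges of duration $n$ have edge fluctuations of order $n^{1/3}$.

\begin{theorem}\label{thm:process}
Let $\pi_1>\dots>\pi_k$ be the $k$-fan from the origin in direction zero in the directed landscape, and set
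\[
\Gamma^k_j(s)=k^{1/6}\Big(\pi_j(1+sk^{-1/4})-\tfrac32k^{1/3}-k^{1/12}s\Big).
\]
As $k\to\infty$, $(\Gamma_j^k(0))_{j\ge1}$ converges in finite-dimensional distributions to $(\chi_j/2)_{j\ge1}$. Moreover, there is a continuous stationary process $\cG$ such that $\Gamma^k_1(s)$ converges in law, uniformly on compact sets, to $\cG(s)-s^2/6$.
\end{theorem}

\subsection{A conjecture on the remaining curves}
Theorem~\ref{thm:process} gives all curves at one time, and the top curve at all times. We do not prove joint convergence of the lower curves as processes, and we do not treat other boundary conditions. We expect the following.

\begin{conjecture}
The whole ensemble $(\Gamma_j^k)_{j\ge1}$ converges. Up to scaling, the same limit describes ordinary edge points of point-to-point geodesic watermelons \cite{BGHH} and of the Gamma-disordered Aztec diamond \cite{DVP}.
\end{conjecture}

\subsection{Three estimates, and the proof of Theorem \ref{thm:main}}
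In this subsection and in Section~\ref{sec:est} we use the drifts of Section~\ref{sec:cusp}, and write
\[
H(a)=\#\{j:X_j>t_0+a\}.
\]
By Proposition~\ref{prop:id}(3) and Lemma~\ref{lem:rank}, $H(a)=h(R)$ for all sufficiently large rectangles $R=[x_1,0]\times[t_0+a,y_2]$.

The first estimate bounds the number of curves that an optimal diagram can use. The second will let us replace a very large rectangle by a bounded one. The third prevents the geodesics from escaping to $-\infty$.

\begin{proposition}\label{prop:loc}
Fix $a<b<c$ and $\e>0$. There is $J$ such that, with probability at least $1-\e$, every hook with more than $J$ cells has negative weight. This holds for the gaps of $\cP$, and for those of $\ell$ when $\min(n,k)$ is large.
\end{proposition}

\begin{proposition}\label{prop:contact}
Let $\tau\ge16$ and $r_0\ge2$. Let $R$ be a unit square on which the least value of $y-x$ is $t_0+\tau$. Then $g_0$ vanishes somewhere on $R$ with probability at most $C\exp\{-\kappa\tau\min(\tau,r_0^2)\}$, where $C$ and $\kappa$ are absolute constants.
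\end{proposition}

\begin{proposition}\label{prop:finite}
For every $j\ge1$ and $\e>0$ there is $a\in\R$ such that $\PP(H(a)\ge j)\ge1-\e$ when $\min(n,k)$ is large.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $a$, let $b$ be large, and put $R_{a,b}=[-b,0]\times[t_0+a,t_0+b]$. By Lemma~\ref{lem:rank} and the additivity of $\mass$, we have $H(a)=h(R_{a,b})$ unless $g_0$ vanishes at a point of $(-\infty,0]\times[t_0+a,\infty)$ with $y-x\ge t_0+b-|a|$. Tile this quadrant by unit squares. At most $C(1+|a|+\tau)$ of them have their least value of $y-x-t_0$ in $[\tau,\tau+1]$. Proposition~\ref{prop:contact} gives
\begin{equation}\label{eq:trunc}
\PP\big(H(a)\ne h(R_{a,b})\big)\le Ce^{-\kappa b},
\end{equation}
uniformly in large $n,k$ and in $a$ in a compact set. The same sum gives
\begin{equation}\label{eq:tail}
\limsup_{\min(n,k)\to\infty}\PP(H(a)\ge1)\le Ce^{-\kappa a^2},\qquad a\ge0 .
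\end{equation}

Compute $h(R_{a,b})$ along the route through $(0,t_0+b)$. For finitely many values of $a$ and a common $b$, these routes are all contained in the longest one. By Lemma~\ref{lem:dyson}(1), the variables $h(R_{a,b})$ are jointly distributed as the optimal ranks for the gaps of $\ell$ and the times $(a,b,2b)$.

Let $w_j^J$ be the greatest weight of rank $j$ among filled diagrams in the $J\times J$ square. It is a continuous function of finitely many curves and of $a$. For $\cP$, the numbers $w^J_0,\dots,w^J_J$ are almost surely distinct. To see this, resample $\cP_{-J},\dots,\cP_{J+1}$ on $(a-1,2b+1)$. Their conditional law is absolutely continuous with respect to independent Brownian bridges. Raising $\cP_{-J},\dots,\cP_0$ by $u$ throughout $[a,2b]$ can be realized as a Cameron--Martin shift of these bridges, and it changes $w_j^J$ by $-ju$. Each tie thus occurs for only one value of a non-degenerate Gaussian coordinate.

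Propositions~\ref{prop:pearcey} and \ref{prop:loc} now imply that the variables $h(R_{a,b})$ converge jointly in law to $h^{\cP}(a,b,2b)$. With \eqref{eq:trunc}, this shows that the limit in \eqref{eq:law} exists and is also the limit of $\PP(H(a_i)\ge j_i,\ 1\le i\le m)$. The absence of ties shows that the law of $h^{\cP}(a,b,2b)$ is continuous in $a$. Since \eqref{eq:trunc} is locally uniform, the limit is continuous in the $a_i$.

Finally, $H(a)\ge j$ if and only if $X_j-t_0>a$. Each $X_j-t_0$ is tight by \eqref{eq:tail} and Proposition~\ref{prop:finite}, so these variables converge jointly to a sequence that satisfies \eqref{eq:law}. By \eqref{eq:scale}, this is the stated convergence. Tightness of $H(a)$ gives $\chi_j\to-\infty$, and \eqref{eq:tail} gives the upper tail bound. For positivity, Lemma~\ref{lem:rank} and the one-cell diagram give
\[
\PP(\chi_1>a)\ge\PP\big(\gamma_0(b)>\gamma_0(a)+\gamma_0(2b)\big).
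\]
This is positive, as one sees by resampling $\cP_0$ between its neighbors.
\end{proof}

\section{Consequences for the directed landscape}\label{sec:dl}

This section proves Theorem~\ref{thm:process}.

\subsection{Convergence at a fixed time}
Fix $k$ and let $n\to\infty$ in Definition~\ref{def:X}. The vector $z_j=(X_j-n)/(2n^{2/3})$ maximizes the sum of the function in (L2) and an independent copy of $W$. These maximizers are tight. Indeed, the function in (L2) is at most $\sum_i a_n(z_i)$, where $a_n$ is its one-path version. The mean of the top eigenvalue of an $n\times n$ Hermitian Brownian motion at time $x$ is at most $2\sqrt{nx}$, so
\[
\EE a_n(z)\le-n^{-1/3}(\sqrt x-\sqrt n)^2\le-\kappa\min(z^2,|z|).
\]
The variable $a_n(0)$ is tight and log-concave, so its moments are bounded. By Lemma~\ref{lem:dyson}(2) and chaining, $|a_n(z)-\EE a_n(z)|$ is at most a tight random multiple of $1+|z|^{3/4}$. The function $W(\mathbf z)-W(0)$ obeys a bound of the same form. This proves tightness.

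By (L2) and (L3), the maximizers converge in law to $\pi(1)$. Now apply Theorem~\ref{thm:main} with $n=n(k)$ growing sufficiently fast. Its scale is $(1+o(1))n^{2/3}k^{-1/6}$, and its centering is $n+3n^{2/3}k^{1/3}$ up to a negligible error. The first assertion of Theorem~\ref{thm:process} follows.

Write $\phi^k(s)=\Gamma_1^k(s)+s^2/6$. By (L1), the process $u\mapsto e^{-2u/3}\pi_1(e^u)$ is stationary. Hence so is
\[
\Psi^k(s)=k^{1/6}\big(e^{-2u/3}\pi_1(e^u)-\tfrac32k^{1/3}\big),\qquad u=sk^{-1/4}.
\]
With $t=1+sk^{-1/4}$, Taylor's formula gives $\phi^k(s)=t^{2/3}\Psi^k(k^{1/4}\log t)+o(1)$, locally uniformly in $s$. Thus $\phi^k(s)\Rightarrow\chi_1/2$ for each $s$, and every locally uniform limit in law of $\phi^k$ is stationary.

By (L1) again, we may regard $\Gamma^k$ as the $k$-fan in a directed landscape $\cL$ that starts at position $-k^{1/2}/2$ at time $-k^{1/4}$ and has direction $-k^{1/4}$. We do so from now on.

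\subsection{Tightness of the top curve}
Let $\pi,\pi'$ be paths of finite length on a common interval. Exchange them on a family of disjoint intervals at whose endpoints they agree, and call the results $\tilde\pi,\tilde\pi'$. Then
\begin{equation}\label{eq:swap}
\|\tilde\pi\|+\|\tilde\pi'\|\ge\|\pi\|+\|\pi'\|.
\end{equation}
For finitely many intervals there is equality. The general case follows because length, an infimum of continuous functionals, is upper semicontinuous.

\begin{lemma}
The sequence $\phi^k$ is tight in $C(\R)$.
\end{lemma}
\begin{proof}
Write $\Gamma=\Gamma_1^k$. Let $s<t$ lie in $[-T-3,T+3]$, and let $\zeta$ be a geodesic between the points of $\Gamma$ at these times. The path $\Gamma\vee\zeta$ stays above $\Gamma^k_2$, so its length is at most that of $\Gamma$. By \eqref{eq:swap}, $\Gamma\wedge\zeta$ is a geodesic.

Let $M=\max(|\Gamma(s)|,|\Gamma(t)|)$. If a geodesic with these endpoints is at distance $d$ from its chord at time $r$, then (L1) gives $d^2/\min(r-s,t-r)\le C\log^2(2+M+d)$. Hence
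\begin{equation}\label{eq:chord}
\Gamma(r)\ge\frac{t-r}{t-s}\Gamma(s)+\frac{r-s}{t-s}\Gamma(t)-C_T\log(2+M)\min(r-s,t-r)^{1/2},
\end{equation}
where the finite random constant $C_T$ depends only on $\cL$ and $T$.

The values of $\Gamma$ at fixed times are tight. Taking $(s,t)=(-T-1,T+1)$ in \eqref{eq:chord} bounds $\Gamma$ from below on that interval. Taking $(r,t)=(T+2,T+3)$ then bounds $\Gamma(s)$ from above, simultaneously for $|s|\le T+1$. Finally, taking $t=T+1$ or $s=-T-1$ bounds the increments of $\Gamma$ on $[-T,T]$ in both directions by a tight multiple of the square root of their duration.
\end{proof}

\subsection{Two fans cross at most three times}
A function has at most three \emph{sign changes} if there are no five increasing times at which it takes non-zero values of alternating sign.

\begin{lemma}\label{lem:cross}
Let $\pi$ be a $k$-fan and $\pi'$ a $k'$-fan, both with deterministic parameters. Suppose that $k'>k$, that $\pi'$ starts at an earlier time than $\pi$, and that $\pi'$ has the smaller direction. Then $\pi_1-\pi'_1$ almost surely has at most three sign changes.
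\end{lemma}
\begin{proof}
Let $\pi$ start at time $t_1$. Put $D(j,t)=\pi_j(t)-\pi'_j(t)$ for $j\le k$, and $D(k+1,t)=-1$. Let $t_2$ be any time so large that $D(j,t_2)>0$ for all $j\le k$. Extend $D$ to $[1,k+1]\times[t_1,t_2]$ by linear interpolation in $j$. Let $\partial$ be the union of the three sides $t=t_1$, $j=k+1$ and $t=t_2$.

We claim that every component $O$ of $\{D\ne0\}$ that meets the side $j=1$ also meets $\partial$. If not, exchange $\pi_j(t)$ and $\pi'_j(t)$ whenever $(j,t)\in O$. This leaves the values at $t_1$ and $t_2$ unchanged. It also keeps both tuples strictly ordered. Indeed, if exactly one of $(j,t)$ and $(j+1,t)$ is in $O$, then $D$ does not have the same strict sign at these points, and so
\[
\min(\pi_j(t),\pi'_j(t))>\max(\pi_{j+1}(t),\pi'_{j+1}(t)),
\]
where $\pi_{k+1}=-\infty$. By \eqref{eq:swap}, both new tuples are optimizers on $[t_1,t_2]$. This contradicts the uniqueness of the fan $\pi$.

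Travel along $\partial$ from $(1,t_1)$ to $(1,t_2)$. The function $D(\cdot,t_1)$ is increasing on $[1,k]$, so the signs that we meet form a subsequence of $-,+,-,+$. Given points of alternating sign on the side $j=1$, join each to $\partial$ by an arc inside its component. Arcs from consecutive points are disjoint, so by planarity their endpoints on $\partial$ occur in the same order. There are therefore at most four such points.
\end{proof}

\subsection{Uniqueness of the limit}
We will show that all subsequential limits of $\phi^k$ are independent random vertical shifts of one ergodic process. Theorem~\ref{thm:main} then determines the law of the shift.

\medskip\noindent\emph{Step 1: an ergodic reference process.}
Call a pair $(\cL,\psi)$, consisting of a directed landscape and a random continuous function, \emph{admissible} if the following holds for each fan $\pi$ with deterministic parameters: almost surely, $\psi(t)-t^2/6-\pi_1(t)$ has at most three sign changes.

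This condition on sign changes is closed under locally uniform convergence. Also, because the marginal law of $\cL$ is fixed, weak convergence of pairs holds jointly with any measurable function of $\cL$, by Lusin's theorem. Hence admissibility passes to weak limits. For a given fan, Lemma~\ref{lem:cross} applies with $\pi'=\Gamma^k$ once $k$ is large. So any subsequential limit of $(\cL,\phi^k)$ is admissible.

The maps $T_r(x,t)=(x-rt/3-r^2/6,\ t+r)$ form a group of shears and translations that preserve the parabola $x=-t^2/6$. They act on landscapes through the field in (L1), sending fans to fans. This action preserves the law of $\cL$, and is ergodic by independence in time. They act on $\psi$ by time shifts, and they preserve admissibility.

Average a subsequential limit of $(\cL,\phi^k)$ over $T_r$, $0\le r\le r_1$, and let $r_1\to\infty$ along a subsequence. Both marginals stay fixed, so we obtain an invariant admissible pair. Almost every ergodic component of its law has a directed landscape as first marginal. We fix such a component $(\cL,\psi)$, for which the bound on sign changes holds for a prescribed countable family of fans: those obtained from some $\Gamma^k$ by moving the starting position a rational distance. The process $\psi$ is stationary and ergodic.

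\medskip\noindent\emph{Step 2: comparison with an arbitrary limit.}
For $v\in\Q$, translate the pair $(\cL,\psi)$ in space by $v$. Realize all these translates with one landscape $\cL$, conditionally independently given $\cL$. We obtain processes $\psi^v$, distributed as $\psi+v$, such that every $\phi^k-\psi^v$ has at most three sign changes.

Let $\phi$ be any subsequential limit in law of $\phi^k$. Pass to a joint limit of $(\phi^k,(\psi^v)_{v\in\Q})$, and average over time shifts as before. This gives a jointly stationary family $(\phi,(\psi^v))$ with the same marginals, in which every $\phi-\psi^v$ has at most three sign changes. By the Poincar\'e recurrence theorem it has none. Thus, almost surely, for each $v$ either $\phi\ge\psi^v$ everywhere or $\phi\le\psi^v$ everywhere.

The function $A(v)=\EE\arctan(\psi(0)+v)$ is an increasing bijection from $\R$ to $(-\pi/2,\pi/2)$. Define a shift-invariant random variable $\xi$ by
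\[
A(\xi)=\lim_{T\to\infty}\frac1T\int_0^T\arctan\phi(t)\,dt .
\]
The corresponding average for $\psi^v$ is $A(v)$. So $\phi\ge\psi^v$ when $v<\xi$, and $\phi\le\psi^v$ when $v>\xi$.

Let $\delta>0$ be rational, and condition on an event $\{i\delta\le\xi<(i+1)\delta\}$ of positive probability. The event is invariant and each $\psi^v$ is ergodic, so the law of $\psi^v$ is unchanged. The conditional law of $\phi$ therefore lies stochastically between those of $\psi+(i-1)\delta$ and $\psi+(i+1)\delta$. Sum over $i$, test against bounded increasing Lipschitz functions of finitely many values, and let $\delta\to0$. We find that $\phi$ is distributed as $\psi+\xi'$, where $\xi'$ is a copy of $\xi$ independent of $\psi$.

\medskip\noindent\emph{Step 3: the law of the shift.}
We know that $\phi(0)$ is distributed as $\chi_1/2$. The tail bound in Theorem~\ref{thm:main} gives
\[
\EE e^{u\psi(0)}\,\EE e^{u\xi}=\EE e^{u\chi_1/2}<\infty\qquad(u\ge0).
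\]
This determines the law of $\xi$. As $\psi$ was fixed before $\phi$ was chosen, all subsequential limits have the same law, which we call that of $\cG$. This completes the proof of Theorem~\ref{thm:process}. \qed

\section{Uniform estimates near the cusp}\label{sec:est}

Exact formulas enter this section only through bounds on \eqref{eq:kernel} and its finite version. The finite version is used only to study the curves next to the cusp and the gap that opens there. Curves of large index are controlled by the Brownian Gibbs property and Lemma~\ref{lem:dyson}.

\subsection{Proofs of Propositions \ref{prop:pearcey} and \ref{prop:contact}}
The points of $\ell$ form a determinantal process whose kernel is \eqref{eq:kernel} with
\[
S_0(w)=t_0w^2/2-E_0w+k\log(1-w/\alpha)+n\log(1+w/\beta),
\]
where the $z$ contour encircles $\alpha$ and $-\beta$ \cite{BH,TW}. The Gaussian factor allows us to open this contour to $\Sigma_r$ for any $0<r<r_0$. Our parameters satisfy $k/\alpha^3=n/\beta^3$ and $k/\alpha^4+n/\beta^4=1$, which gives
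\[
S_0'(w)=-\frac{w^3}{(1-w/\alpha)(1+w/\beta)} .
\]
Let $w=\rho e^{\ii\vartheta}$ with $\cos3\vartheta=0$. Then
\[
\frac{d}{d\rho}\Re S_0(w)=\varsigma\,\frac{\rho^3\,(1+\rho^2/(\alpha\beta))}{|1-w/\alpha|^2\,|1+w/\beta|^2},
\]
where $\varsigma=1/2$ on the four rays of $\Sigma_r$ and $\varsigma=-1$ on the imaginary axis. The fraction is at least $\rho^3/(2(1+\rho/r_0)^2)$. Therefore
\begin{equation}\label{eq:descent}
\Re S_0\ge\kappa\rho^2\min(\rho,r_0)^2\ \text{ on the rays},\qquad\Re S_0\le-\kappa\rho^2\min(\rho,r_0)^2\ \text{ on }\ii\R .
\end{equation}
Since $S_0(w)\to-w^4/4$ locally uniformly, the kernel converges locally uniformly to the Pearcey kernel.

To follow the labels, let $\mathcal N=\mathcal N(\tau,x)$ be the number of points above $x$ at time $\tau$, minus $k$. Thus $\ell_i(\tau)>x$ exactly when $\mathcal N\ge i$.

\begin{lemma}\label{lem:count}
If $\min(n,k)\to\infty$ and $\tau$ converges, then $\mathcal N(\tau,x)$ converges in law, to a limit depending only on $x$ and the limit of $\tau$. If $\tau\ge16$, $r_0\ge2$ and $|x|\le\tau/16$, then $\PP(\mathcal N\ne0)\le C\exp\{-\kappa\tau\min(\tau,r_0^2)\}$.
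\end{lemma}
\begin{proof}
Split the equal-time kernel as $K=K_\alpha+K_\beta$, according to the pole enclosed by the $z$ contour. Evaluating residues shows that $K_\alpha$ is an idempotent with range spanned by $x^je^{\alpha x}$, $0\le j<k$, and that $K_\beta$ annihilates this range. For $|\zeta|=1$, multiply the identities
\[
\EE\zeta^{\mathcal N+k}=\det(I+(\zeta-1)\mathbf 1_{>x}K),\qquad\zeta^{-k}=\det(I+(\zeta^{-1}-1)K_\alpha)
\]
to obtain
\[
\EE\zeta^{\mathcal N}=\det\big(I+(\zeta-1)\mathbf 1_{>x}K_\beta+(\zeta^{-1}-1)\mathbf 1_{\le x}K_\alpha\big).
\]
In the trace of a power of the last perturbation, the real variables may be integrated first, since $\Re z<0$ for $K_\beta$ and $\Re z>0$ for $K_\alpha$. Thus $\EE\zeta^{\mathcal N}$ is the Fredholm determinant on $\Sigma_r$ of the identity plus
\[
\mathsf K(z,z')=\frac{\eta(z')\,e^{-S_{\tau,x}(z')}}{(2\pi\ii)^2}\int_{\ii\R}\frac{e^{S_{\tau,x}(w)}\,dw}{(w-z)(w-z')},
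\]
where $\eta=\zeta-1$ on the left half of $\Sigma_r$ and $\eta=1-\zeta^{-1}$ on the right half. For $r\ge1$ we have $|w-z|\ge1/2$. By Hadamard's inequality, the $m$-th term of the Fredholm series is at most $m^{m/2}(C\Theta)^m/m!$, where
\[
\Theta=\int_{\Sigma_r}|e^{-S_{\tau,x}(z)}|\,|dz|\int_{\ii\R}|e^{S_{\tau,x}(w)}|\,|dw| .
\]
With $r=1$, \eqref{eq:descent} and dominated convergence show that $\EE\zeta^{\mathcal N}$ converges uniformly in $\zeta$. This proves the first claim.

For the second, take $r=\min(\sqrt\tau/4,r_0/2)\ge1$. On the arcs of $\Sigma_r$ we have $|S_0|\le r^4\le\tau r^2/16$, and on its rays $\Re S_0\ge0$. On all of it, $\Re z^2\ge|z|^2/2$ and $|xz|\le\tau|z|^2/16$. So $\Re S_{\tau,x}(z)\ge\tau|z|^2/8$, and $\Theta\le Ce^{-\tau r^2/16}$. Hence $|\EE\zeta^{\mathcal N}-1|\le C\Theta$. Average over the unit circle.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pearcey}]
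Let $\min(n,k)\to\infty$, with $\tau$ converging. The number of Pearcey points in $[-L,L]$ tends to infinity in probability as $L\to\infty$ \cite[Section 2.3]{DXZ}, and the Pearcey process is symmetric under $x\mapsto-x$. Since $\mathcal N(\tau,0)$ is tight, for each large $M$ there is $L$ such that the events $\ell_M(\tau)\in[-L,0]$ and $\ell_{-M}(\tau)\in[0,L]$ each eventually have probability at least $1/4$. A log-concave variable that lies in $[-L,L]$ with probability at least $1/4$ has all moments bounded in terms of $L$. So each $\ell_i(\tau)$ has bounded moments.

By Lemma~\ref{lem:count}, $\ell_i(\tau)$ converges in law, to a limit that depends only on the limit of $\tau$. Consequently the means converge locally uniformly. Lemma~\ref{lem:dyson}(2) and Kolmogorov's criterion now give tightness of the curves. Let $\cP$ be a subsequential limit. It inherits Lemma~\ref{lem:dyson}(2),(3). Tightness of $\mathcal N(\tau,x)$ shows that no points are lost in the limit, so the points of $\cP$ form the Pearcey process.

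Suppose that $\gamma_i$ vanishes somewhere in a bounded interval. Its mean is non-decreasing and its centered part is H\"older continuous of every order below $1/2$. So for all small $\delta$ we have $\gamma_i\le\delta^{2/5}$ at the preceding point of $\delta\Z$. The kernel is smooth, so the two-point function is locally $O(|x-y|^2)$. The probability that two points in a bounded region are this close at one of the grid times is therefore $O(\delta^{-1}\delta^{6/5})$, which tends to zero. Thus $\cP$ is non-intersecting.

A non-intersecting locally uniform limit of Brownian Gibbs ensembles is Brownian Gibbs, by the proof of \cite[Proposition 3.7]{CH}. Finally, the points of $\cP$ determine its curves up to a shift of the labels. Lemma~\ref{lem:count} gives $\PP(\cP_0(\tau)>0>\cP_1(\tau))\to1$, which fixes the shift. So the limit is unique.
\end{proof}

The uniqueness just proved shows that $(\cP_i)$ and $(-\cP_{1-i})$ have the same law.

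\begin{proof}[Proof of Proposition~\ref{prop:contact}]
Apply Lemma~\ref{lem:count} with $x=\pm\tau/16$. Outside an event of the stated probability, $g_0\ge\tau/8$ at the corner of $R$ where $y-x$ is least. The mean of $g_0$ is least at that corner, by Lemma~\ref{lem:dyson}(3). By Lemma~\ref{lem:dyson}(2), applied on horizontal and vertical segments, $g_0-\EE g_0$ has sub-Gaussian increments with variance parameter at most a constant times the distance. By chaining, its oscillation on $R$ exceeds $\tau/16$ with probability at most $Ce^{-\kappa\tau^2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:loc}}
A hook with $m$ cells gains at most order $\sqrt m$ from the fluctuations of the curves, and pays the distance spanned by $m+1$ of them. The next two lemmas show that the payment is the larger. We state them for $\ell$, writing $g_i=\ell_i-\ell_{i+1}$. The same proofs apply to $\cP$.

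\begin{lemma}\label{lem:hook}
There are absolute constants $C,\kappa$ such that, for all $a<b<c$ and $J\ge1$, the following holds with probability at least $1-Ce^{-\kappa J}$. Every hook, with contents $i,\dots,j$ and $m=j-i+1$ cells, has weight at most
\[
C\sqrt{(c-a)\max(m,J)}-\big(\ell_i(a)-\ell_{j+1}(a)\big).
\]
\end{lemma}
\begin{proof}
The weight is
\[
\sum_{l=i}^j\big(g_l(b)-g_l(s'_l)\big)+\sum_{l=i}^j\big(g_l(a)-g_l(s_l)\big)-\big(\ell_i(a)-\ell_{j+1}(a)\big).
\]
By Lemma~\ref{lem:dyson}(3), centering the $g_l$ can only increase the two sums. Let $Y$ be the supremum over fillings of the centered sums. By Lemma~\ref{lem:dyson}(2), we may replace the centered curves by independent Brownian motions $B_l$ when bounding $\EE e^{uY}$ for $u>0$.

Both sequences of times are monotone on $l\ge0$ and on $l<0$. On each such range of indices, summation by parts expresses $\sum_l(B_l-B_{l+1})(s_l)$ as two end terms plus or minus the weight of a path. A last passage value across $m+1$ Brownian motions in time $c-a$ has mean at most $2\sqrt{(m+1)(c-a)}$, and is sub-Gaussian with variance parameter $c-a$. Hence
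\[
\EE e^{uY}\le\exp\big\{Cu\sqrt{m(c-a)}+Cu^2(c-a)\big\}.
\]
So $Y>C\sqrt{(c-a)\max(m,J)}$ has probability at most $e^{-\max(m,J)}$, if $C$ is large. For each $m$ there are at most $m$ choices of $(i,j)$, and a union bound finishes the proof.
\end{proof}

\begin{lemma}\label{lem:spread}
Fix $a\in\R$ and $K,\e>0$. There is $J$ such that, for large $\min(n,k)$, with probability at least $1-\e$ we have $|\ell_j(a)-\ell_0(a)|\ge K\sqrt{|j|}$ for all indices with $|j|\ge J$.
\end{lemma}
\begin{proof}
The idea is that $j$ curves confined to a width $K\sqrt j$ would press $\ell_1$ against $\ell_0$, although these two curves stay apart in the limit. We treat $j>0$; the other case is symmetric.

Put $T=4(K+3)^2$ and $I=[a-T,a]$. By Proposition~\ref{prop:pearcey}, there are $M,\eta>0$ such that $\max_I|\ell_0|\le M$ and $\min_Ig_0>\eta$ with probability at least $1-\e/4$. By Lemma~\ref{lem:dyson}(2),(3),
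\[
\PP\Big((\ell_0-\ell_j)(a-T)>(\ell_0-\ell_j)(a)+\sqrt j\Big)\le e^{-j/(4T)} .
\]
Let $E_j$ be the event that $\max_I|\ell_0|\le M$ and that $\ell_j\ge-(K+2)\sqrt j$ at both ends of $I$. It is enough to prove that
\begin{equation}\label{eq:press}
\PP\big(E_j,\ \min\nolimits_Ig_0>\eta\big)\le e^{-\kappa\eta\sqrt j}
\end{equation}
for all large $j$, uniformly in $n$ and $k$, since these bounds are summable.

Condition on everything except $\ell_1,\dots,\ell_j$ in the interior of $I$, and suppose that $E_j$ occurs. Removing the lower boundary $\ell_{j+1}$ increases the probability that $\min_Ig_0>\eta$. Let $Q$ be the top curve of $j$ non-intersecting bridges with the given endpoints and no boundary curves, and let
\[
G(s)=\PP(Q<\ell_0+s\text{ on }I).
\]
By the Gibbs property, the conditional probability in question is at most $G(-\eta)/G(0)$. The function $G$ is log-concave by Pr\'ekopa's theorem.

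Let $Q^0$ be the top curve of $j$ non-intersecting bridges with all endpoints zero. By monotonicity, $Q$ lies stochastically between $Q^0-(K+2)\sqrt j$ and $Q^0+M$. At the midpoint of $I$, $Q^0$ is $K+3$ times the top eigenvalue of a $j\times j$ GUE matrix, whose mean is asymptotic to $2\sqrt j$. For large $j\ge M^2$, Gaussian concentration gives $G(0)\le e^{-\kappa j}$. Also $G(C\sqrt j)\ge1/2$ for a constant $C=C(K)$, because $Q^0$ is bounded by the norm of a Hermitian Brownian bridge. Log-concavity yields
\[
\frac{G(-\eta)}{G(0)}\le\left(\frac{G(0)}{G(C\sqrt j)}\right)^{\eta/(C\sqrt j)},
\]
which proves \eqref{eq:press}.
\end{proof}

For a hook with contents $i,\dots,j$ and $m$ cells, we have $i\le0\le j$, and one of $|i|$ and $j+1$ is at least $m/2$. Proposition~\ref{prop:loc} follows from the two lemmas on taking $K>C\sqrt{2(c-a)}$. \qed

\subsection{Proof of Proposition \ref{prop:finite}}
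We will find a large square on which $\mass$ is much greater than $w_1$, and then use $\mass\le h\max(w_1,0)$. The bound on $w_1$ needs an estimate of the Pearcey density before the cusp.

\begin{lemma}\label{lem:density}
For $\tau\le-1$, the Pearcey kernel satisfies $K(\tau,x;\tau,x)\le C(|\tau|^{1/2}+|x|^{1/3})$.
\end{lemma}
\begin{proof}
Write $S=S_{\tau,x}$. On the hyperbola $z=u+\ii v$, $v^2=3u^2+|\tau|$, the derivative $S'(z)=8u^3+2|\tau|u-x$ is real. Let $u_*\pm\ii v_*$ be its zeros there, and $S_*$ the value of $\Re S$ at these points. On the hyperbola, $\Re S\ge S_*+|\tau|(u-u_*)^2$. On the line $w=u_*+\ii v$,
\[
\Re S=S_*-(v^2-v_*^2)^2/4\le S_*-|\tau|(|v|-v_*)^2/4 .
\]
Move the contours in \eqref{eq:kernel} to the hyperbola and this line. The residue at $z=w$ contributes $v_*/\pi$. The slope of the hyperbola is at most $\sqrt3$, so $|w-z|\ge\kappa(|u-u_*|+||v|-v_*|)$, where $u=\Re z$ and $v=\operatorname{Im}w$. The remaining double integral is therefore bounded by a constant. Since $|u_*|\le|x|^{1/3}$, the lemma follows.
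\end{proof}

Let $\sigma(\tau)=\EE\gamma_0(\tau)$. This function is continuous, positive and non-decreasing.

\begin{lemma}\label{lem:cell}
For $\e>0$ there are $\eta>0$ and an integer $L$ with the following property. If $b-a=c-b=Ls^2$ and $s\le\sigma\le2s$ on $[a,c]$, then
\[
\PP\Big(\gamma_0(b)-\min_{[a,b]}\gamma_0-\min_{[b,c]}\gamma_0>\eta s\Big)\ge1-\e .
\]
\end{lemma}
\begin{proof}
The variable $\gamma_0(b)$ is non-negative and log-concave with mean at least $s$. Hence $\PP(\gamma_0(b)\le3\eta s)\le C\eta$, and we choose $\eta$ to make this at most $\e/2$.

Divide $[a,b]$ into $L$ intervals of length $s^2$. By Markov's inequality there is $M=M(\e)$ such that, with probability at least $1-\e/8$, at least half of them have $\gamma_0\le Ms$ at both ends. Condition on $\gamma_0$ at the division points, on $\cP_0+\cP_1$, and on all other curves. By the Gibbs property, the pieces of $\gamma_0$ are independent Brownian bridges of variance two, conditioned to stay positive and below a given curve. Removing this upper boundary raises them.

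A bridge of variance two and duration $s^2$ from $xs$ to $ys$, with $x,y>\eta$, conditioned to stay positive, stays above $\eta s$ with probability
\[
\frac{1-e^{-(x-\eta)(y-\eta)}}{1-e^{-xy}} .
\]
For $x,y\le M$ this is at most a constant less than one, depending only on $M$ and $\eta$. So for large $L$ we have $\min_{[a,b]}\gamma_0\le\eta s$ with probability at least $1-\e/4$. The same holds on $[b,c]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
\emph{Step 1: a window on which $\sigma$ is nearly constant.}
There are arbitrarily large $T$, and $0<s\le\sigma(0)$ depending on $T$, such that
\[
s\le\sigma\le2s\ \text{ on }[-T,-T+2D],\qquad\text{where }D=sT^{3/4}.
\]
This is clear if $\sigma(-\infty)>0$. Otherwise choose $T_m\to\infty$ with $\sigma(-T_m)=2^{-m}$. The sum of $(T_m-T_{m-1})/T_m$ diverges, so $T_m-T_{m-1}\ge2^{1-m}T_m^{3/4}$ for infinitely many $m$. Take $T=T_m$ and $s=2^{-m}$ for such $m$.

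Let $R=[-D,0]\times[t_0-T,t_0-T+D]$, so that $H(-T)\ge h(R)$. In what follows, $T$ is large and fixed before $\min(n,k)\to\infty$.

\emph{Step 2: a lower bound on $\mass(R)$.}
The square $R$ contains $\lfloor D/(Ls^2)\rfloor^2$ squares of side $Ls^2$ with disjoint interiors. Use one-cell diagrams, Lemma~\ref{lem:cell}, Lemma~\ref{lem:dyson}(1) and Proposition~\ref{prop:pearcey}. For large $\min(n,k)$, each of these squares has $\mass>\eta s$ with probability at least $1-2\e$. By Markov's inequality, at least half of them do, with probability at least $1-4\e$. On this event, additivity gives
\[
\mass(R)\ge\frac{\eta T^{3/2}}{8L^2\sigma(0)} .
\]

\emph{Step 3: an upper bound on $w_1(R)$.}
We first work with $\cP$ at time $-T$. For $r\ge T^{5/4}$, Lemma~\ref{lem:density} bounds the expected number of points in $[-r,r]$ by $Cr^{7/5}$. By Markov's inequality along dyadic values of $r$, with probability tending to one as $T\to\infty$, this number is at most $r^{10/7}$ for all $r\ge T^{5/4}$. By symmetry, $\EE\cP_0=\sigma/2$. Lemma~\ref{lem:dyson}(2), applied to the increment on $[-T,0]$, then shows that $|\cP_0(-T)|\le T$ with probability tending to one.

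On these events, any $m+1$ consecutive points that include $\cP_0(-T)$, with $m\ge T^2$, span a distance at least $m^{7/10}/2$. Apply Lemma~\ref{lem:hook} with $J=T^2$ and $c-a=2D\le CT^{3/4}$. For $m\ge T^2$ its positive term is at most $Cm^{11/16}$, and $11/16<7/10$, so such hooks have negative weight. All other hooks have weight at most $CT^{11/8}$. By Propositions~\ref{prop:pearcey} and \ref{prop:loc}, for large $\min(n,k)$ we also have $w_1(R)\le CT^{11/8}$, with probability at least $1-\e$.

Together, the two bounds give $H(-T)\ge\kappa T^{1/8}$ with probability at least $1-5\e$, where $\kappa$ depends on $\e$ but not on $T$. Choose $T$ so that this is at least $j$.
\end{proof}

\section{Proofs of the identity and the basic lemmas}\label{sec:basic}

We prove the identity at positive temperature, where it is a statement of linear algebra, and then let the temperature tend to zero.

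\begin{proof}[Proof of Proposition~\ref{prop:id}]
Suppose first that $f$ is smooth. Let $E$ be the $N\times N$ matrix with ones on the superdiagonal and zeros elsewhere. Let $U(x,y)$ solve
\[
\partial_yU=U\,(\operatorname{diag}f'(y)+E),\qquad U(x,x)=I .
\]
Then $U(x,y)U(y,z)=U(x,z)$. For $x<y$, each minor of $U(x,y)$ is the integral of $e^{\text{weight}}$ over the jump times of disjoint paths joining the corresponding lines. Let $\Delta_r(x,y)>0$ be the minor on the first $r$ rows and last $r$ columns. Until Step 3, we redefine $\lambda_r=\log(\Delta_r/\Delta_{r-1})$ and use the corresponding gaps $g_i$.

\emph{Step 1: two moving bases.}
Let $a_i(x)$ be the $i$-th row of $U(x,y_1)$, and let $c_j(y)$ be the $(N+1-j)$-th column of $U(y_1,y)$. Then $-\partial_xa_i=f_i'a_i+a_{i+1}$ and $\partial_yc_j=f'_{N+1-j}c_j+c_{j+1}$, where $a_{N+1}$ and $c_{N+1}$ are zero. For $x<y$, Gaussian elimination gives
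\[
\tilde a_i\in a_i+\operatorname{span}(a_1,\dots,a_{i-1}),\qquad\tilde c_j\in c_j+\operatorname{span}(c_1,\dots,c_{j-1}),\qquad\tilde a_i\tilde c_j=d_i\delta_{ij},
\]
with $d_i=(-1)^{i-1}e^{\lambda_i}$. The vector $\partial_y\tilde a_i$ lies in the span of $a_1,\dots,a_{i-1}$. Differentiating $\tilde a_ic_j=0$ for $j<i$ shows that it annihilates $c_1,\dots,c_{i-2}$ and has product $-d_i$ with $c_{i-1}$. So $\partial_y\tilde a_i=e^{\lambda_i-\lambda_{i-1}}\tilde a_{i-1}$. In the same way, $-\partial_x\tilde c_j=e^{\lambda_j-\lambda_{j-1}}\tilde c_{j-1}$.

The vectors $v_j=\tilde c_j/d_j$ form the basis dual to $(\tilde a_i)$, and the vectors $u_i=\tilde a_i/d_i$ form the basis dual to $(\tilde c_j)$. Hence
\[
\partial_xu_i=e^{-g_{i-k}}u_{i+1},\qquad\partial_yv_j=-e^{-g_{j-k}}v_{j+1},\qquad u_iv_j=(-1)^{i-1}e^{-\lambda_i}\delta_{ij},
\]
with the derivatives equal to zero for index $N$. Solving these equations from the corner $(x_1,y_1)$ gives
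\[
u_i(x_2,y_1)=\sum_lP_{il}\,u_l(x_1,y_1),\qquad v_j(x_1,y_2)=\sum_l(-1)^{l-j}Q_{jl}\,v_l(x_1,y_1).
\]
Here $P_{il}$ is the integral of $\prod_{r=i}^{l-1}e^{-g_{r-k}(s_r,y_1)}$ over $x_2>s_i>\dots>s_{l-1}>x_1$. Likewise, $Q_{jl}$ is the integral of $\prod_{r=j}^{l-1}e^{-g_{r-k}(x_1,s_r)}$ over $y_2>s_j>\dots>s_{l-1}>y_1$.

\emph{Step 2: a generating polynomial.}
Let $A(x)$ have rows $a_1,\dots,a_k$ and let $C(y)$ have columns $c_1,\dots,c_k$. Put $M_{ij}=A(x_i)C(y_j)$. The matrix $\Pi=C(y_1)M_{11}^{-1}A(x_1)$ fixes $v_l(x_1,y_1)$ for $l\le k$ and annihilates it for $l>k$. Define
\begin{equation}\label{eq:Z}
Z(\zeta)=\frac{\det\big(A(x_2)(\Pi+\zeta(I-\Pi))C(y_2)\big)}{\det\big(A(x_2)\,\Pi\, C(y_2)\big)}=\det\big(I+\zeta(\mathcal X-I)\big),
\end{equation}
where $\mathcal X=M_{12}^{-1}M_{11}M_{21}^{-1}M_{22}$. The ratio does not change if we replace the rows of $A(x_2)$ by $u_i(x_2,y_1)$, $i\le k$, and the columns of $C(y_2)$ by $v_j(x_1,y_2)$, $j\le k$. Writing $[k]=\{1,\dots,k\}$, the Cauchy--Binet formula gives
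\[
Z(\zeta)=\sum_{V\subseteq[N],\,|V|=k}\zeta^{|V\setminus[k]|}\det P_{[k],V}\,\det Q_{[k],V}\,\exp\Big\{\sum_{l\in[k]}\lambda_l-\sum_{l\in V}\lambda_l\Big\},
\]
with $\lambda$ evaluated at $(x_1,y_1)$.

Write $V=\{k+1-p+\nu_p:1\le p\le k\}$, where $\nu$ is a Young diagram in the $k\times n$ rectangle. Then $|V\setminus[k]|$ is the rank of $\nu$, and the exponent is $\sum_{\square\in\nu}g_\square(x_1,y_1)$. Each of the two minors is an integral over the jump times of $k$ non-colliding particles that travel from $[k]$ to $V$. The $q$-th jump of the particle started at $k+1-p$ carries the gap $g_{q-p}$. The conditions on the jump times say exactly that they approach the corner $(x_1,y_1)$ as $p$ or $q$ increases. So the coefficient of $\zeta^j$ in $Z$ is the integral of the exponential of \eqref{eq:weight} over all filled diagrams of rank $j$, for the route through $(x_1,y_1)$. By uniform approximation this holds for continuous $f$.

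The reflection $f_i(t)\mapsto-f_{N+1-i}(-t)$ exchanges the two routes. It transposes each $M_{ij}$ and exchanges $M_{11}$ with $M_{22}$, so it replaces $\mathcal X$ by a matrix conjugate to its transpose. Thus both routes give the same polynomial $Z$. Moreover,
\begin{equation}\label{eq:Z1}
Z(1)=\det\mathcal X=\frac{\Delta_k(x_1,y_1)\Delta_k(x_2,y_2)}{\Delta_k(x_1,y_2)\Delta_k(x_2,y_1)} .
\end{equation}

\emph{Step 3: zero temperature.}
Replace $f$ by $\theta f$ and let $\theta\to\infty$. By Laplace's method, $\theta^{-1}\log\Delta_r\to F_r$ uniformly on $R$. Hence $\theta^{-1}$ times the logarithm of the coefficient of $\zeta^j$ tends to $w_j(R)$, for either route. This proves (1), and \eqref{eq:Z1} proves (2).

For (3), note that the columns of $C(y_1)$ are the last $k$ coordinate vectors. In blocks of sizes $n$ and $k$, we therefore have
\[
\Pi=\begin{pmatrix}0&0\\ \Xi&I\end{pmatrix}.
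\]
By Cramer's rule, each entry of $\Xi$ is, up to sign, a minor of $A(x_1)$ that uses one of the first $n$ columns, divided by $\Delta_k(x_1,y_1)$. In such a minor one path stays on the lines of smaller drift throughout $[x_1,y_1]$. So, for any $L$, once $x_1$ is sufficiently negative we have $\limsup_\theta\theta^{-1}\log\|\Xi\|\le-L$.

If $\Xi$ is replaced by zero, the coefficient of $\zeta^j$ in the numerator of \eqref{eq:Z} becomes, up to a common sign, the partition function of $k$ disjoint paths from $x_2$ to $y_2$ of which exactly $j$ are on the first $n$ lines at time $y_1$. Let $G_j$ be its exponential growth rate, for $0\le j\le\min(n,k)$. This is the greatest weight of $k$ disjoint paths whose $j$ largest exit times from line $n$ are at least $y_1$ and whose other exit times are at most $y_1$.

The entries of $A(x_2)$ and $C(y_2)$ grow at an exponential rate that does not depend on $x_1$. For $L$ large, the terms involving $\Xi$ are therefore negligible in every coefficient, and $w_j(R)=G_j-G_0$. The least $j$ that maximizes $G_j$ is the number described in (3).
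\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
It is enough to enlarge one side of $R$ at a time. For a suitable choice of route, this decreases $a$ or increases $c$, while leaving $b$ and the gaps on $[a,c]$ unchanged. Let $\omega$ and $\omega'$ be maximizers of least rank for $R$ and $R'$. Form $\omega\wedge\omega'$ by intersecting the diagrams and their intervals, and $\omega\vee\omega'$ by taking unions. The first is a filled diagram for $R$, the second is one for $R'$, and their weights have the same sum as those of $\omega$ and $\omega'$. So $\omega\wedge\omega'$ is a maximizer for $R$, and $h(R)\le h(R')$. If $\mass(R)=\mass(R')$, then $\omega$ is a maximizer for $R'$, and the reverse inequality holds too.

Now suppose that $g_0>0$ on $R$. Subdivide $R$ into rectangles on which every gap oscillates by at most $\delta$. On each of them, every cell contributes at most $2\delta$ to \eqref{eq:weight}, and the cell $(1,1)$ contributes at most $2\delta-\min_Rg_0$. There are at most $nk$ cells, so for small $\delta$ every non-empty diagram has negative weight. Additivity gives $\mass(R)=0$.
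\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dyson}]
(1) By translation and reflection, consider the route that follows $\lambda(0,t)$ for $t\le b$ and $\lambda(b-t,b)$ for $t\ge b$. Each half has the correct law, and $\Lambda$ is Markov. It remains to show that the halves are independent given $\lambda(0,b)$.

All multi-path passage values from time $0$ to time $b$ are functions of the Gelfand--Tsetlin pattern that the Robinson--Schensted--Knuth map associates with $f|_{[0,b]}$ \cite{DNV}. So the second half is a function of this pattern and of the independent increments of $f$ at negative times. Given $\lambda(0,b)$, the pattern is independent of the first half. For zero drift this is the standard fact that it is conditionally uniform \cite{OC,BBO}. It remains true with drift, because the Girsanov density is a function of the pattern.

(2) The law of $\Lambda$ does not depend on the order of the drifts, and by taking limits we may suppose that $\mu_1>\dots>\mu_N$. By the Karlin--McGregor formula, the density of $(\Lambda(t_1),\dots,\Lambda(t_m))$ with respect to the corresponding Brownian marginal is proportional to the product of three kinds of factor:
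\begin{itemize}
\item the Vandermonde determinant at time $t_1$;
\item the probabilities that Brownian bridges between consecutive configurations do not intersect;
\item $\det(e^{\mu_ix_j})$ at the final configuration $x$.
\end{itemize}
The last is $e^{\mu\cdot x}$ times the probability that Brownian motions with drift $\mu$ started from $x$ never meet. Each factor is log-concave on the Weyl chamber, the probabilities by Pr\'ekopa's theorem. The convex comparison is now Harg\'e's inequality \cite{Ha}: a random vector with log-concave density relative to a Gaussian law is, after centering, dominated in convex order by the centered Gaussian.

(3) Let $G$ be a GUE matrix and $\mathsf A=\operatorname{diag}(\mu)$. Then $\Lambda(t)$ is distributed as $\sqrt t$ times the spectrum of $G+\sqrt t\,\mathsf A$. It suffices to show that the mean gaps of $G+u\mathsf A$ are non-decreasing in $u\ge0$. Let $x_i$ and $e_i$ be its ordered eigenvalues and unit eigenvectors. The derivative of $x_r-x_{r+1}$ in $u$ is
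\[
Y=\langle e_r,\mathsf Ae_r\rangle-\langle e_{r+1},\mathsf Ae_{r+1}\rangle .
\]
Given the eigenvalues, the eigenvectors have density proportional to $\exp\{u\sum_ix_i\langle e_i,\mathsf Ae_i\rangle\}$ with respect to Haar measure. Exchanging $e_r$ and $e_{r+1}$ preserves Haar measure, changes the sign of $Y$, and multiplies this density by $e^{-u(x_r-x_{r+1})Y}$. Hence $\EE Y\ge0$.
\end{proof}

\end{document}
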